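\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\tw}{\mathsf{tw}}
\newcommand{\diam}{\mathsf{diam}}
\newcommand{\ball}{\mathsf{ball}}
\newcommand{\dimF}{\dim_{\mathsf{f}}}
\newcommand{\dimS}{\dim_{\mathsf{s}}}
\newcommand{\dimC}{\dim_{\mathsf{c}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathbb{G}}

\title{The complexity of TSP in a metric space is a quasisymmetric invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the exponent of exact TSP in every compact doubling metric space $X$ that has no local cut points, in a scale-invariant sense. The space need not be Euclidean or self-similar, and need not contain a single rectifiable curve. We attach to $X$ a number $D$, its \emph{separator dimension}. On $n$ points of $X$ with polynomial spread, TSP can be solved in time $2^{n^{1-1/D+o(1)}}$. The exponent $1-1/D$ cannot be lowered unless 3-SAT has circuits of truly subexponential size for infinitely many input lengths. The same exponent is optimal, unconditionally, for the pathwidth of spanners.

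The number $D$ is invariant under quasisymmetric maps. Hence so is the complexity of TSP, although these maps change optimal tours completely and can raise the fractal dimension without bound. On combinatorially Loewner spaces $D$ is the conformal dimension, and in general it can be smaller.

The lower bound needs gadgets with exactly balanced costs in a space whose distances are unknown. We obtain them from a Borsuk--Ulam theorem.
\end{abstract}

\section{Introduction}

TSP on $n$ points of $\mathbb{R}^d$ can be solved in time $2^{O(n^{1-1/d})}$ \cite{BBKK}. Sidiropoulos and Sridhar \cite{SS} showed that, up to a logarithmic factor in the exponent, $d$ can be replaced by the fractal dimension of the input. Sidiropoulos, Singhal and Sridhar \cite{SSS} then designed special Euclidean sets on which this is nearly optimal.

These results leave the basic question open. Suppose that we are \emph{given} the space from which the points come. Which of its properties decides how hard TSP is? We answer this for a broad class of metric spaces. Fractal dimension turns out to give only an upper bound.

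\subsection{Definition of separator dimension}

Throughout, $(X,d)$ is a compact metric space with more than one point. Its \emph{fractal dimension} $\dimF(X)$ \cite{SS}, also called Assouad dimension, is the infimum of all $\alpha$ such that an $r$-separated subset of a ball of radius $R\geq r$ has $O((R/r)^\alpha)$ points. We always assume that it is finite, that is, that $X$ is doubling.

The \emph{spread} of a finite set is the ratio of its largest and smallest distances. An \emph{$(n,\kappa)$-set} is a subset of $X$ with at most $n$ points and spread at most $n^\kappa$. A graph on points of $X$ is \emph{$\kappa$-packed} if, for every $r$, each ball of radius $r$ contains an endpoint of at most $\kappa$ edges of length in $[r,2r]$. Let $t(n,\kappa)$ be the largest treewidth of a $\kappa$-packed graph on an $(n,\kappa)$-set. We put
\[
s(X)=\sup_{\kappa\geq 1}\ \limsup_{n\to\infty}\frac{\log t(n,\kappa)}{\log n},
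\qquad
\dimS(X)=\frac{1}{1-s(X)},
\]
and call $\dimS(X)$ the \emph{separator dimension}.

We say that $X$ is \emph{well connected} if the following hold for some $L\geq 1$.
\begin{itemize}
\item[(C1)] Any $x,y\in X$ are joined by a path of diameter at most $L\,d(x,y)$.
\item[(C2)] Any two points at distance $r$ from a point $x$ are joined by a path in $\{y: r/L\leq d(x,y)\leq Lr\}$.
\end{itemize}
This is a form of annular linear connectivity \cite{Mac10}, the standard quantitative way of excluding local cut points.

\subsection{Why is fractal dimension not enough?}

A homeomorphism $f:X\to Y$ is \emph{quasisymmetric} if, for some homeomorphism $\eta$ of $[0,\infty)$, the inequality $d(x,y)\leq t\,d(x,z)$ implies $d(fx,fy)\leq \eta(t)\,d(fx,fz)$. The \emph{conformal dimension} $\dimC(X)$ is the infimum of $\dimF(Y)$ over all quasisymmetric images $Y$ of $X$.

For example, give the unit square the metric $\|x-y\|^{1/10}$. Its fractal dimension is now $20$, and every nonconstant curve has infinite length. Yet the change of metric is quasisymmetric, and we show that the exponent of TSP is still exactly $1/2$. In the other direction, a quasisymmetric map may lower the fractal dimension. The bound of \cite{SS} then improves, even though the algorithm never sees the map.

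\subsection{Our results}

\textbf{Exact algorithms.}
For every $X$, $\kappa$ and $\eps>0$, TSP on $(n,\kappa)$-sets can be solved in time $2^{O(n^{s(X)+\eps})}$ (Theorem~\ref{thm:alg}). The algorithm uses only the distance matrix. Outside Euclidean space, some bound on the spread is necessary even in dimension zero (Appendix~\ref{sec:spread}).

\textbf{Lower bounds.}
Our main result, Theorem~\ref{thm:main}, is that this exponent is optimal in \emph{every} well connected space. For every $\eps>0$, there are a $\kappa$ and infinitely many $n$ such that 3-SAT with $n^{s(X)-\eps}$ clauses reduces to TSP on $(n,\kappa)$-sets of $X$. The reduction is unconditional. It is non-uniform, since $X$ need not have a finite description.

Refutations of the Exponential Time Hypothesis have recently been announced. As in \cite{Bar}, we therefore use a weaker assumption, here in its form for circuits.
\begin{quote}
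\emph{Weak ETH.} For every $\beta<1$ and all large $m$, 3-SAT with $m$ clauses has no circuits of size $2^{m^\beta}$.
\end{quote}
Under this assumption, the exponent of TSP in $X$ is exactly $1-1/\dimS(X)$. We do not settle the lower bound for spaces that are not well connected.

\textbf{Spanners and pathwidth.}
For every $X$, the optimal exponent for the pathwidth of spanners is $s(X)$ (Theorem~\ref{thm:span}).

\textbf{Computing the dimension.}
For connected $X$ the separator dimension is a quasisymmetric invariant, so $\dimS\leq\dimC\leq\dimF$ (Theorem~\ref{thm:qs}). We prove that $\dimS=\dimC$ for all combinatorially Loewner spaces (Theorem~\ref{thm:clp}). These include cubes, the Menger sponge, the Sierpi\'nski carpet, all compact Ahlfors regular Loewner spaces, and their quasisymmetric images \cite{BK}. For instance, the exponent is $3/4$ for the $3$-sphere with its Carnot--Carath\'eodory metric, which is modeled on the Heisenberg group. For the carpet, the running example of \cite{SS}, it is $1-1/\dimC$, where $\log_3 6<\dimC<\log_3 8=\dimF$ \cite{Kwa,KL}. Conformal dimension is not the general answer: some well connected spaces have $\dimS\leq 2$ and arbitrarily large $\dimC$ (Theorem~\ref{thm:planar}).

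\subsection{Related work}

The lower bounds for geometric TSP that we know of place gadgets at explicit coordinates. This is so in $\mathbb{R}^d$ \cite{IPS,MS}, on the Cantor crossbars of \cite{SSS}, and in the hyperbolic plane \cite{KB}. Our replacement for explicit coordinates is a \emph{conductor}: a finite set along a given continuum whose traversal cost is almost independent of where the tour enters and leaves. Its construction is inspired by the topological proof of necklace splitting \cite{Alon}.

Packed graphs are close to the thick ball systems of \cite{SW,SS} and the lanky graphs of Le and Than \cite{LT}. The latter paper has separator bounds in terms of fractal dimension for general doubling metrics. The exponent $s(X)$ is an analogue of the separation profile \cite{BST}, which was linked to conformal dimension by Hume, Mackay and Tessera \cite{HMT}; see also \cite{HM}. Using treewidth to route a hard instance follows Marx \cite{Marx}. Our Hamiltonicity gadgets are variants of those of Garey, Johnson and Tarjan \cite{GJT}.

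\subsection{Notation and definitions}

Balls are closed. Constants may depend on $X$, $\kappa$ and $\eps$, but never on $n$ or on a location or scale in $X$. We write $a\ll b$ when the constant $a>0$ is chosen small enough in terms of $b$ and the constants fixed earlier. For finite sets, $T+T'$ is the symmetric difference, and repeated points are counted modulo $2$.

We use one simple fact about treewidth. Map the vertices of $G$ to vertices of $W$, and its edges to walks between the images. If every vertex of $W$ lies on at most $c$ walks, then
\begin{equation}\label{eq:transfer}
\tw(G)\leq 2c\,(\tw(W)+1).
\end{equation}
Indeed, in a tree decomposition of $W$ we replace each vertex by the endpoints of the edges whose walks visit it.

\subsection{Organization}

Sections~\ref{sec:sep} and~\ref{sec:alg} contain the upper bounds. Section~\ref{sec:layout} embeds graphs in $X$, Section~\ref{sec:cond} constructs conductors, and Section~\ref{sec:lower} combines the two to prove the main theorem. Section~\ref{sec:span} treats spanners, and Section~\ref{sec:conf} compares $\dimS$ with $\dimC$.

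\section{A separator theorem}\label{sec:sep}

The first lemma is the random ball argument of Har-Peled \cite{HP}, as used in \cite{SS,LT}.

\begin{lemma}\label{lem:sep}
If $\alpha>\max\{1,\dimF(X)\}$, then $t(n,\kappa)=O(n^{1-1/\alpha})$. In particular $s(X)<1$.
\end{lemma}

\begin{proof}
Fix $\lambda$ such that every subset of a ball of radius $2r$ is covered by $\lambda$ balls of radius $r/2$ centered in that subset. Let $U$ be a set of $k>2\lambda$ vertices. Let $\ball(x,r)$ be a smallest ball centered in $U$ that contains at least $k/(2\lambda)$ of them. Then $\ball(x,2r)$ contains at most $k/2$.

Cut $U$ by a ball around $x$ with radius uniform in $[r,2r]$. For $i\geq1$, there are $O(\min\{2^{i\alpha},k\})$ edges within $U$ that have length in $[2^{-i}r,2^{1-i}r]$ and an endpoint in $\ball(x,2r)$. Each is cut with probability at most $2^{1-i}$, so together they contribute $O(k^{1-1/\alpha})$ in expectation. Longer edges contribute $O(1)$ per dyadic length, hence $O(\log n)$ in all. Recursing on both sides proves the claim.
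\end{proof}

\begin{theorem}\label{thm:qs}
If $X$ is connected and $f:X\to Y$ is quasisymmetric, then $s(X)=s(Y)$. Consequently $\dimS(X)\leq\dimC(X)$.
\end{theorem}

\begin{proof}
The space $Y$ is doubling, $f^{-1}$ is quasisymmetric, and since $X$ is connected we may take $\eta(t)=C\max\{t^a,t^{1/a}\}$ \cite[Chapters 10, 11]{Hei}. Thus $f$ preserves polynomial spread.

Let $G$ be $\kappa$-packed. Suppose that the images of edges $ab$ and $a'b'$ have length in $[r,2r]$, and that $fa$ and $fa'$ lie in one ball of radius $r$. Quasisymmetry of $f^{-1}$ shows that $d(a,a')$ and $d(a,b')$ are $O(d(a,b))$, and symmetrically with the two edges exchanged. So all such edges have comparable lengths and lie in a ball of comparable radius. There are $O(1)$ of them, and $f(G)$ is $O(1)$-packed.

This gives $s(X)\leq s(Y)$, and equality follows by symmetry. The last statement follows from Lemma~\ref{lem:sep}, because connected spaces have fractal dimension at least $1$.
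\end{proof}

\section{Exact algorithms}\label{sec:alg}

\begin{lemma}\label{lem:packed}
Optimal tours, minimum spanning trees and greedy $(1+\eps)$-spanners are $O(1)$-packed.
\end{lemma}

\begin{proof}
Let $\eps\leq1$, and orient the edges, in the case of a tour along the tour. By doubling, it suffices to exclude two edges $ab$ and $a'b'$ of length in $[r,2r]$ with $d(a,a'),d(b,b')<\eps r/4$. In a tour, replacing them by $aa'$ and $bb'$ would be an improvement. In the other two cases, shorter edges already join $a$ to $a'$ and $b$ to $b'$, with stretch at most $2$ in the case of the spanner. The greedy procedure would then reject the later of the two edges.
\end{proof}

\begin{theorem}\label{thm:alg}
For all $\kappa$ and $\eps>0$, TSP on $(n,\kappa)$-sets of $X$ can be solved with $2^{O(n^{s(X)+\eps})}$ additions and comparisons of distances.
\end{theorem}

\begin{proof}
Compute a minimum spanning tree $M$, and let $G$ be its union with an unknown optimal tour. By Lemma~\ref{lem:packed}, $G$ has treewidth $O(n^{s(X)+\eps/2})$ and degree $O(\log n)$. Its pathwidth is $O(\tw(G)\log n)$. Hence the points have an ordering in which every prefix is left by at most $w=O(n^{s(X)+\eps/2}\log^2n)$ edges of $G$.

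We search over all such orderings by dynamic programming. A state consists of a set $A$ that is left by at most $w$ edges of $M$, a set of at most $w$ edges from $A$ to its complement, and a pairing of these edges. Its value is the least length found for a system of disjoint paths that covers $A$ and joins the edges as prescribed. A transition adds one point and chooses its two tour edges, closing a cycle only at the last point.

Since $M$ is connected, $A$ is determined by the edges of $M$ that leave it and one more bit. So there are $n^{O(w)}$ states. Every complete sequence of transitions gives a tour, and the ordering above gives an optimal one.
\end{proof}

\section{Laying out graphs in a metric space}\label{sec:layout}

In Sections~\ref{sec:layout}--\ref{sec:lower}, $X$ is well connected.

\subsection{Meshes}

A \emph{scale function} is a $1$-Lipschitz function $h:X\to(0,\diam X]$. A set is \emph{small} if its diameter is at most $h(x)/2$ for one of its points $x$. On a small set $h$ varies by a factor of at most $3$, and we write $h$ for any one of its values there. Two sets are \emph{$\delta$-separated} if $d(x,y)\geq\delta\max\{h(x),h(y)\}$ for all $x$ in one and $y$ in the other.

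Fix $\sigma_0\ll1/L$. A \emph{mesh} for $h$ is a maximal set of points with $d(u,v)\geq\sigma_0\min\{h(u),h(v)\}$. Two of them are adjacent if $d(u,v)\leq3\sigma_0\min\{h(u),h(v)\}$. This graph is finite, has bounded degree, and is $O(1)$-packed. For each $x$, fix a mesh point $[x]$ within $\sigma_0h(x)$ of $x$. Applying $[\cdot]$ to a fine subdivision of a path gives a walk in the mesh, the \emph{shadow} of the path.

\begin{lemma}\label{lem:mesh}
Let $G$ be a $\kappa$-packed graph on an $(n,\kappa)$-set $P$. Some mesh has a connected subgraph $W$ with $O(n\log n)$ vertices such that $\tw(G)=O(\tw(W)\log n)$. The ratio of $\diam(W)+\max_W h$ to $\min_W h$ is $n^{O(1)}$. Only (C1) is needed.
\end{lemma}

\begin{proof}
We may assume that $G$ is connected. Let $r_0$ be the least distance in $P$, and let $h(x)=\min\{d(x,P)+r_0,\diam X\}$. Replace each edge by a path as in (C1), and let $W$ be the union of the shadows. On $W$ the function $h$ lies between $r_0$ and $O(\diam P)$, and each dyadic range of its values accounts for $O(n)$ vertices. The shadow of an edge of length $r$ stays within $O(r)$ of that edge. So each vertex lies on $O(1)$ shadows per dyadic length, and \eqref{eq:transfer} applies.
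\end{proof}

\subsection{Layouts}

We need two ways of modifying a path.

\begin{lemma}\label{lem:detour}
For every $k$ there is $C_k$ with the following property. Let $|Z|\leq k$, and let $\gamma$ be a path whose ends are at distance at least $C_kr$ from $Z$. Then some path with the same ends stays within $C_kr$ of $\gamma$ and at distance at least $r$ from $Z$.
\end{lemma}

\begin{proof}
Start with $Z'=Z$ and $r'=r$. While two points of $Z'$ are within $20L^2r'$ of each other, delete one of them and multiply $r'$ by $21L^2$. Then $Z$ remains within $r'$ of $Z'$. For each $z\in Z'$, use (C2) to replace the part of $\gamma$ between its first and last visits to $\ball(z,2Lr')$. The new part has distance between $2r'$ and $2L^2r'$ from $z$. These annuli are disjoint.
\end{proof}

A \emph{$\lambda$-quasi-arc} is an arc in which the diameter of every subarc is at most $\lambda$ times the distance between its ends. The next lemma is immediate from \cite[Theorem 1.1]{Mac08}.

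\begin{lemma}[Tukia; Mackay \cite{Mac08}]\label{lem:arc}
For every $\eps>0$ there is $\lambda$ such that the $\eps r$-neighborhood of any path of diameter at most $r$ with distinct ends contains a $\lambda$-quasi-arc with the same ends.
\end{lemma}

A \emph{$\delta$-layout} of a multigraph consists of small sets of two kinds. Each vertex $a$ has an \emph{island} $K_a$, a connected finite union of paths with diameter at least $\delta h$. Each edge $ab$ has a \emph{bridge}, a path from $K_a$ to $K_b$. Any two of these sets must be $\delta$-separated, except for an island and an incident bridge. By doubling, the degree is bounded in terms of $\delta$.

Let $\rho\ll\delta$. To \emph{trim} a bridge, keep its part from the last point within $\rho h$ of $K_a$ to the next point within $\rho h$ of $K_b$. Then join the ends of this part to the islands by \emph{connectors} of diameter $O(\rho h)$. To \emph{subdivide} a bridge, trim it, and declare the middle part an island and the connectors bridges. Subdividing all bridges gives an $\Omega(\rho)$-layout in which every bridge has diameter $O(\rho h)$. Moreover, the two islands at a bridge have diameter $\Omega(\delta h)$, and everything else is at distance $\Omega(\delta h)$ from that bridge.

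\begin{lemma}\label{lem:layout}
There is $\delta>0$, depending only on $X$, such that for every mesh there is a $\delta$-layout of a multigraph $F$ with the following properties. Every mesh point $v$ is a vertex of $F$, and $v\in K_v$. Adjacent mesh points $u,v$ are joined in $F$ by a path with $O(1)$ edges, laid out inside $\ball(u,h(u)/1000)$. All islands and bridges have diameter at most $h/1000$.
\end{lemma}

\begin{proof}
Initially there are no bridges, and $K_v$ is a path from $v$ of diameter $\sigma_0h(v)/10$. Color the mesh edges $uv$ with $O(1)$ colors so that the balls $\ball(u,h(u)/2)$ of one color are disjoint. We treat one color per round. Each round turns a $\delta$-layout into a $\delta'$-layout, where $\delta'$ depends only on $\delta$.

A round begins by subdividing all bridges with $\rho\ll\delta$. Consider an edge $uv$ of the current color. The number of bridges meeting its ball is bounded in terms of $\delta$. The initial paths at $u$ and $v$ are connected, so they contain points whose distance from all these bridges is an arbitrarily large multiple of $\rho h$. By (C1) and Lemmas~\ref{lem:detour} and~\ref{lem:arc}, these points are joined by a $\lambda$-quasi-arc $\gamma$ of diameter $O(\sigma_0h)$ that stays $\rho h$ away from all bridges.

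Choose $\rho_2\ll\rho_1\ll\rho$, and say that a point is \emph{near} an island if it is within $\rho_2h$ of it. Put $I_0=K_u$. Given $I_i\neq K_v$, let $\gamma_i$ be the subarc of $\gamma$ from the last point near $I_i$ to the next point near another island $I_{i+1}$. The islands $I_i$ are distinct, so we reach $K_v$ in $O(1)$ steps. Each $\gamma_i$ has diameter $\Omega(\rho h)$ and stays $\rho_2h$ away from all islands. Cut a subarc of diameter $\rho_1h$ off each end of $\gamma_i$, and add it to the nearby island, together with a connector of diameter $O(\rho_2h)$. The rest of $\gamma_i$ becomes a new bridge.

Islands have grown by only $O(\rho_1h)$, so they remain separated from each other and from non-incident old bridges. Now compare a new bridge with another new bridge, or with a piece added to a non-incident island. One of the subarcs that we cut off lies between them on $\gamma$. Their distance is therefore at least $\rho_1h/\lambda-O(\rho_2h)$. So we have a layout again.

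Later rounds only double the length of the $u$--$v$ path. Every island and bridge stays very close to one initial path or one quasi-arc, which gives the diameter bounds.
\end{proof}

\subsection{Linkages and grids}

For small $\sigma$, let $F_\sigma$ be the graph that Lemma~\ref{lem:layout} gives for the scale function $\sigma h$. In this subsection $[x]$ refers to its mesh. Disjoint subgraphs of $F_\sigma$ are laid out on $\Omega(\sigma)$-separated sets. Applying Lemma~\ref{lem:detour}, taking the shadow, and replacing mesh edges by paths of $F_\sigma$, we obtain the following for $\sigma\ll1/k$, with a new constant $C_k$.

\begin{itemize}
\item[$(*)$] Let $Z$ be a set of at most $k$ vertices of $F_\sigma$. Let $\gamma$ be a small path whose ends $x,y$ are at distance at least $C_k\sigma h$ from the islands of $Z$. Then $F_\sigma-Z$ has a path from $[x]$ to $[y]$ laid out within $C_k\sigma h$ of $\gamma$.
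\end{itemize}

\begin{lemma}\label{lem:link}
For every $M$ and $\eps\in(0,1/20)$ there is $\delta>0$ with the following property. Let $K$ be path-connected with diameter at most $h/4$, and let $x_1,\ldots,x_M,y_1,\ldots,y_M\in K$, not necessarily distinct. Then the $\eps h$-neighborhood of $K$ contains $M$ pairwise $\delta$-separated paths. After renumbering the $y_i$, the $i$-th path starts within $\eps h$ of $x_i$ and ends within $\eps h$ of $y_i$.
\end{lemma}

\begin{proof}
Move the $2M$ points along paths of diameter at most $\eps h/2$ until they are $\Omega(\eps h/M)$ apart. Take $\sigma\ll\eps/M$. For any set of fewer than $M$ vertices of $F_\sigma$, some $x_i$ and some $y_j$ are at distance at least $C_M\sigma h$ from its islands. By $(*)$, this set does not separate $[x_i]$ from $[y_j]$ in the part of $F_\sigma$ laid out within $\eps h$ of $K$. Apply Menger's theorem.
\end{proof}

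Recall that a \emph{tangle} of order $\theta$ in a graph $G$ selects one orientation $(A,B)$ of every separation of order less than $\theta$, so that no three selected sides $A$ cover $G$ and none contains all vertices.

\begin{lemma}[Marx, Seymour and Wollan \cite{MSW}]\label{lem:msw}
For all $k\leq g$ there is $\theta$ with the following property. Suppose that $G$ has a tangle of order $\theta$ and a set of $k$ roots, and that no selected separation $(A,B)$ of order less than $k$ has all roots in $A$. Then $G$ has a $g\times g$ grid minor in which the first $k$ branch sets of the first column each contain a root.
\end{lemma}

From now on, $F$ denotes the graph of Lemma~\ref{lem:layout} with every edge subdivided once.

\begin{lemma}\label{lem:grids}
For every $M$ and every large enough $g$ there is $\sigma>0$, independent of $h$, such that $F_\sigma$ has a minor $F^*$ of the following form. Each vertex $a$ of $F$ is replaced by a $g\times g$ grid, modeled within $h/500$ of $K_a$. Each edge is replaced by $M$ edges between the two grids. At each grid these edges end at distinct vertices, which form an initial segment of the first column.
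\end{lemma}

\begin{proof}
Subdivide with $\rho\ll\delta/(10L^2)^M$. Consider a bridge, and a point $x$ on it. For a suitable constant $C$, both of its islands meet the spheres around $x$ of radii $(10L^2)^iC\rho h$, for $1\leq i\leq M$. No other island or bridge comes close to these spheres. So (C2) gives $M$ separated paths between the two islands, which replace the bridge. We now have a $\delta_1$-layout of $F$ with $M$-fold edges.

Trim all bridges with $\rho_1\ll\delta_1$, and let $\sigma\ll\rho_1$. Let $G_a$ be the subgraph of $F_\sigma$ induced by the vertices whose islands are within $\rho_1h/10$ of $K_a$. For each bridge $e$ from $K_a$ to $K_b$, follow its shadow in $F_\sigma$ and erase loops, obtaining a path $P_e$. Since $e$ is trimmed, all visits of $P_e$ to $G_a$ precede all its visits to $G_b$. Call the last vertex of $P_e$ in $G_a$ a \emph{root} of $a$, and add to $G_a$ the part of $P_e$ up to this root. Do the same at $b$. The graphs $G_a$ remain disjoint, and the middle parts of the paths $P_e$ join their roots disjointly.

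Let $k$ be the number of roots of $a$, and let $\theta\geq k$ be as in Lemma~\ref{lem:msw}. Given a set $Z$ of fewer than $\theta$ vertices of $G_a$, call $x\in K_a$ \emph{clear} if it is at distance at least $C_\theta\sigma h$ from the islands of $Z$. By $(*)$, the vertices $[x]$ with $x$ clear lie in one component of $G_a-Z$. Select the orientation of each separation that has this component in $B$. For small $\sigma$, any three such sets $Z$ leave a common clear point, because $K_a$ is connected and has diameter at least $\delta_1h$. So we have a tangle.

Suppose that $|Z|<k$. The $k$ bridges at $K_a$ are separated, so one of them, say $e$, is far from all islands of $Z$. Its start is clear and $P_e$ avoids $Z$, so its root is not in $A$. Thus Lemma~\ref{lem:msw} applies to every $G_a$.
\end{proof}

\section{Conductors}\label{sec:cond}

Let $S\subset X$ be finite, and let $T\subset X$ be a finite set of even size. Define $F_S(T)$ as the infimum of the lengths of multigraphs on points of $X$ whose set of odd vertices is $T$ and in which $S$ lies in one component. Thus $F_S(\{x,y\})$, for $x,y\in S$, is the length of a shortest walk from $x$ to $y$ through all of $S$. Let $\|T\|$ be the least length of a perfect matching of $T$. Adding a matching to a multigraph shows that
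\begin{equation}\label{eq:lip}
|F_S(T)-F_S(T')|\leq\|T+T'\|.
\end{equation}

We will find sets $S$ for which $F_S$ is almost constant. The topological input is the following Borsuk--Ulam theorem; see also \cite[Section 6.2]{Mat}.

\begin{lemma}[\"Ozaydin; Volovikov \cite{Vol}]\label{lem:bu}
Let $\G=(\mathbb{Z}/2)^k$. Every continuous $\G$-equivariant map from the $|\G|$-fold join of $\G$ to $\mathbb{R}^{\G}$ takes a value with all coordinates equal.
\end{lemma}

\begin{theorem}\label{thm:cond}
For every $\eta>0$ there is $N$ with the following property. Let $K\subset X$ be compact and path-connected, with diameter at most $h/4$. Then there are a set $S$ of at most $N$ points, within Hausdorff distance $\eta h$ of $K$, and a number $c$, such that
\[
|F_S(T)-c|\leq \eta h\,(|T|+1)\qquad\text{for every even }T\subseteq S.
\]
\end{theorem}

\begin{proof}
Scale so that $h=1$. It suffices to prove the statement with $O(\eta)$ in place of $\eta$. Choose distinct points $p_0,\ldots,p_k\in K$ that are $\eta$-dense in $K$, with $k\geq1$ bounded in terms of $\eta$. (If $K$ is a point, take $S=K$.) Put $n_0=2^k+k+2$. Let $Q\subset K$ be an $(\eta/n_0)$-dense set of bounded size that contains all $p_i$.

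\emph{Step 1: legs.}
Let $J$ be a large constant, to be fixed in Step 2. Put $M=2J|Q|$ and $\eps=\eta/(100M)$. Lemma~\ref{lem:link} gives $M$ separated paths that start within $\eps$ of $p_0$, of which $2J$ end within $\eps$ of each $q\in Q$.

Let $\zeta\leq\eps$ be a constant below their separation. On each path, start at its first point and repeatedly move to the last point at distance $\zeta$ from the current one. Stop when the end of the path is at distance less than $\zeta$. We call the resulting sequence a \emph{leg}. All steps have length exactly $\zeta$, and all points of all legs are at least $\zeta$ apart. In particular their number is bounded.

Divide the legs into $J$ groups, each with two legs for every $q\in Q$, and let $\A_j$ be the union of the first $j$ groups. For a nonempty set $\A$ of legs, write $S_\A$ for its points, $\ell_\A$ for its total length, and $\partial\A$ for the sum of its endpoints. Define
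\[
N_\A(T)=F_{S_\A}(T+\partial\A)-\ell_\A .
\]
Additional legs can be added to any multigraph, and attached near $p_0$ by doubled edges of length at most $2\eps$. Hence
\begin{equation}\label{eq:mono}
N_{\A'}(T)\leq N_\A(T)+\eta\qquad\text{whenever }\A\subseteq\A'.
\end{equation}

\emph{Step 2: saturation.}
We have $\|\partial\A_j\|\leq\eta$, since the legs come in pairs. A closed walk through $S_{\A_j}$ has length at least $\ell_{\A_j}$, since all distances are at least $\zeta$. Also $N_{\A_j}(\emptyset)\leq\eta$. By \eqref{eq:lip}, therefore, $|N_{\A_j}(T)|\leq|T|+\eta$ for all even $T\subseteq Q$. This bound does not depend on $J$. So if $J$ is large enough, there are $j<j'$ such that $N_{\A_j}$ and $N_{\A_{j'}}$ differ by at most $\eta$ on all even subsets of $Q$. Put $\Phi=N_{\A_j}$. By \eqref{eq:mono},
\begin{equation}\label{eq:sat}
|N_\A(T)-\Phi(T)|\leq2\eta\qquad\text{for }\A_j\subseteq\A\subseteq\A_{j'}\text{ and even }T\subseteq Q.
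\end{equation}
Thus adding a further leg only shifts the argument of one fixed function $\Phi$.

\emph{Step 3: a shift that makes $\Phi$ flat.}
Let $\G\cong(\mathbb{Z}/2)^k$ be the group of even subsets of $\{p_0,\ldots,p_k\}$. Take a path $\gamma:[0,1]\to K$ with $\gamma(i/k)=p_i$. Each $T\in\G$ is the image under $\gamma$ of the boundary of a unique union $I_T$ of intervals $[(i-1)/k,i/k]$.

A point of the $2^k$-fold join of $\G$ is a formal convex combination $x=\sum_l\lambda_lT_l$. Divide $[0,1]$ into consecutive intervals $J_l$ of lengths $\lambda_l$. Let $T(x)$ be the image under $\gamma$, modulo $2$, of the boundary of $\bigcup_l(J_l\cap I_{T_l})$. This set has at most $n_0$ points. It depends continuously on $x$ with respect to $\|\cdot\|$. Adding $T$ to every $T_l$ adds $T$ to $T(x)$. Hence the map
\[
x\mapsto\bigl(\Phi(T(x)+T)\bigr)_{T\in\G}
\]
is equivariant, and it is continuous by \eqref{eq:lip}. By Lemma~\ref{lem:bu} there is an $x$ for which all coordinates equal one number $c_0$.

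\emph{Step 4: the conductor.}
Round $T(x)$ to an even set $T_0\subseteq Q$ with $\|T(x)+T_0\|\leq\eta$. Let $\A$ consist of $\A_j$ and, for each $q\in T_0$, one leg to $q$ from group $j+1$. Then $\|\partial\A+T_0\|\leq\eta$. Put $S=S_\A$. For $T\in\G$, \eqref{eq:lip} and \eqref{eq:sat} give
\[
F_S(T)=\ell_\A+N_\A(T+\partial\A)=\ell_\A+\Phi(T+T(x))+O(\eta)=\ell_\A+c_0+O(\eta).
\]
The set $S$ is within Hausdorff distance $O(\eta)$ of $K$. An arbitrary even $T\subseteq S$ can be rounded to an element of $\G$ at cost $O(\eta|T|)$.
\end{proof}

Since $K$ is connected, any two points of $S$ are joined by a sequence in $S$ with steps at most $3\eta h$. So $j$ paths covering $S$ can be connected by $j-1$ doubled edges of this length. It follows that
\begin{equation}\label{eq:paths}
\text{any $j$ paths that cover $S$ have total length at least } c-O(j\eta h).
\end{equation}

\section{Lower bounds}\label{sec:lower}

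\subsection{From formulas to Hamiltonian cycles}

\begin{lemma}\label{lem:ham}
For every $\eps>0$ there is $\delta>0$ with the following property. Let $W$ be a connected subgraph of a mesh with $N$ vertices, and let $\varphi$ be a 3-CNF formula with $m\leq\tw(W)/N^\eps$ clauses. Then there is a bipartite graph $H$ with $O(N)$ vertices and with degrees $2$ and $3$ that is Hamiltonian if and only if $\varphi$ is satisfiable. It has a $\delta$-layout by sets of diameter at most $h/50$, each within $h$ of a vertex of $W$.

A circuit of polynomial size computes $H$ from $\varphi$. Near each vertex of $W$, the layout is one of $O(1)$ fixed possibilities, and the circuit also computes which.
\end{lemma}

\begin{proof}
\emph{Constraints.}
Call a path \emph{forced} if it has inner vertices and they all have degree $2$. We insert two kinds of \emph{nodes} into a cycle made of forced paths, the \emph{backbone}.

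A \emph{digon} is a pair of parallel edges, of which a Hamiltonian cycle uses exactly one. A \emph{clause node} consists of a path $a_1\cdots a_6$ on the backbone, a cycle $b_1\cdots b_6$, and the edges $a_ib_i$. The edges $a_2a_3$, $a_4a_5$, $b_2b_3$, $b_4b_5$ and $b_6b_1$ are replaced by forced paths. Each of the three remaining squares is traversed either by its $a$-edge and $b$-edge, or by its two rungs. If no square uses its rungs, or two do, a short cycle closes. So the possible traversals are exactly those that omit one of the three \emph{slots} $a_1a_2$, $a_3a_4$, $a_5a_6$. The node is planar, with the slots on the outside.

A \emph{link} between two edges is the requirement that exactly one of them be used. Transform $\varphi$ into an instance of 1-in-3-SAT of size $O(m)$. Take a clause node for each clause. For each occurrence of a variable take a digon, whose edges stand for the two literals, and link the edge of the occurring literal to its slot. Link consecutive digons of one variable so that they agree. A Hamiltonian cycle that respects the links exists if and only if $\varphi$ is satisfiable. Each node has $O(1)$ links.

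\emph{Routing.}
We use a standard consequence of the approximate max-flow min-cut theorem \cite{FHL,Marx}. There are a distribution $\mu$ on $V(W)$ and a random path for each pair of vertices, such that the path between two independent $\mu$-points visits any given vertex with probability $O(\log N/\tw(W))$.

Place the nodes at independent $\mu$-points, and route the links along such paths. The links split into $O(1)$ matchings, and within a matching the routes are independent. A given vertex lies on $r$ routes of one matching with probability at most $(O(\log N)/N^\eps)^r$. By a union bound, with probability at least $1/2$ every vertex carries $O(1/\eps)$ routes. Success can be checked, so a circuit can try polynomially many fixed random strings, one of which works for each $\varphi$. By Lemma~\ref{lem:layout}, the routes transfer with bounded congestion to a connected subgraph $F_0$ of $F$ with $O(N)$ vertices.

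\emph{A surface.}
Apply Lemma~\ref{lem:grids} with large constants $M$ and $g$, and let $\Delta$ be the maximum degree of $F$. At each grid in turn, keep about a $1/\Delta$ fraction of each incident bundle of edges, so that the bundles occupy disjoint intervals of the first column. To do this, scan the column until some bundle has filled its quota, and repeat with the other bundles. By the Erd\H{o}s--Szekeres theorem, we can thin each bundle once more so that its orders at the two ends are equal or opposite. Every bundle keeps $\Omega(\sqrt M/\Delta)$ edges.

This defines a surface $\Sigma$ with a disc for each vertex of $F_0$ and a band, possibly twisted, for each edge. Draw the backbone as the boundary of a thin neighborhood of a spanning tree of $F_0$, and insert each node in its disc. Draw the links as curves along their routes. We can arrange that links cross only each other and forced paths, that they do so only inside discs, and that each disc has $O(1)$ crossings. This bound does not depend on $M$ or $g$.

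\emph{Removing the links.}
Consider a link between edges $e$ and $f$ that crosses no edge of the graph. Subdivide each of $e$ and $f$ by four vertices, and join corresponding vertices by four forced \emph{rungs} drawn along the link. A Hamiltonian cycle uses alternate edges of each subdivided edge. If it uses the same positions on both, it closes a short cycle. Otherwise it runs through all four rungs, from one end of $e$ to the other or from one end of $f$ to the other. So the gadget enforces the link. Further links of $e$ or $f$ are attached to its first segment.

If a link crosses a forced path, insert a digon into that path. Split the link into two, ending at the two edges of the digon. The new constraints are equivalent to the old one. Process the links one at a time: split the link at all its crossings with the current graph, and replace the pieces by rungs. Later links cross these rungs, which are forced paths.

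The result is a graph $H$ drawn in $\Sigma$ without crossings. Its vertices of degree $3$ lie on disjoint even cycles, joined by forced paths. Subdivide the forced paths so that $H$ is bipartite and no edge passes through two bands. Each disc holds a plane graph of bounded size, and each band holds boundedly many parallel edges.

\emph{The layout.}
A plane graph of bounded size, with terminals on its outer face, is a minor of a large grid with the terminals at prescribed early positions of the first column, in the same order. So for large $M$ and $g$, the graph $H$ is a minor of $F^*$, and hence of $F_\sigma$. The layout of $F_\sigma$ gives the layout of $H$. Fix one model for each of the $O(1)$ possible pictures in a disc. The last assertion follows.
\end{proof}

\subsection{From Hamiltonian cycles to tours}

Call the vertices on one side of $H$ \emph{cities}, and those on the other side \emph{districts}. A city will become a single point, and a district a conductor.

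\begin{lemma}\label{lem:tripod}
There is a constant $\delta'>0$ with the following property. Each city can be placed at a point $z$ and given a radius $r_z$, with $\delta'h\leq r_z\leq\delta h/100$. For each neighbor $u$ of $z$ there is an \emph{arm}, a path from $K_u$ that ends at its first visit to $\ball(z,r_z)$. Let $K'_u$ be the union of $K_u$ and its arms. Then the sets $K'_u$ are pairwise $\delta'$-separated. Each city is $\delta/2$-separated from the other cities, from the islands of all districts, and from all arms of other cities.
\end{lemma}

\begin{proof}
Consider a city with island $I$ and bridges $e_i$ to islands $K_{u_i}$. By Lemma~\ref{lem:arc}, a very thin neighborhood of $e_1\cup I\cup e_2$ contains a $\lambda$-quasi-arc from $K_{u_1}$ to $K_{u_2}$. Trim it with $\rho\ll\delta/\lambda$, and let $\alpha$ be the middle part. Since $e_1$ and $e_2$ are separated, $\alpha$ passes very close to $I$.

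If the degree is $2$, let $z$ be such a point of $\alpha$. Otherwise follow a path from $K_{u_3}$ through $e_3$ and $I$, and then along a short connector to $\alpha$. Stop when it first comes within $\rho h$ of $\alpha$, and let $z$ be the nearest point of $\alpha$. This point is also very close to $I$, because $e_3$ is separated from $e_1$ and $e_2$.

Put $r_z=2\rho h$. The arms are the two ends of $\alpha$ with their connectors, and the third path, each stopped at its first visit to $\ball(z,r_z)$. The third arm is at least $\rho h$ away from $\alpha$. The two parts of $\alpha$ are at least $r_z/\lambda$ apart, since $z$ lies between them. Each is at least $\rho h$ away from $K_{u_1}$ and $K_{u_2}$. Each is also $\Omega(\delta h/\lambda)$ away from the opposite end of $\alpha$, and so is far from the opposite connector. All other separations are inherited from the layout.
\end{proof}

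Fix $\pi\ll\delta'$. The next lemma balances costs exactly. This is necessary because an error at a large scale would swamp the gadgets at small scales.

\begin{lemma}\label{lem:district}
For each district $u$ there are a number $c_u$ and a set $P_u$ of $O(1)$ points within $\pi h$ of $K'_u$ with the following property. Cover $P_u$ by $j$ disjoint paths. Charge each of their $2j$ ends $x$ either $d(x,z)-r_z$, for some neighbor $z$ of $u$, or $10\pi h$. Let the \emph{cost} be the total length plus the charges.
\begin{itemize}
\item[(i)] If $j=1$ and the ends are charged to two prescribed distinct neighbors, the minimum cost is exactly $c_u$.
\item[(ii)] If $j\geq2$, or if some end is charged $10\pi h$, the cost is at least $c_u+\pi h$.
\end{itemize}
\end{lemma}

\begin{proof}
Scale so that $h=1$. Let $z_i$ be the neighbors of $u$, with radii $r_i$, and fix $\xi\ll\pi$. For $t\in[\pi,2\pi]$, let $y_i(t)$ be the first point of the $i$-th arm at distance $r_i+t$ from $z_i$. Apply the pigeonhole principle to a bounded number of equally spaced values of $t$. By doubling, there are values $\pi_u-\tau$ and $\pi_u+\tau$ such that
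\[
d\bigl(y_i(\pi_u-\tau),\,y_i(\pi_u+\tau)\bigr)\leq\xi\qquad\text{for all }i,
\]
where $\tau\leq\xi$ is bounded below by a constant.

Put $R_i=r_i+\pi_u$. Let $K$ be the union of $K_u$ and the arms up to $y_i(\pi_u+\tau)$, so that $d(z_i,K)=R_i+\tau$. Let $S$ and $c$ be given by Theorem~\ref{thm:cond} for $K$, with $\eta\ll\tau$. We add one movable point $w_i$ for each $i$. It ranges over a path of diameter $O(\xi)$ from $y_i(\pi_u+\tau)$ to $y_i(\pi_u-\tau)$. Write
\[
b_i=d(w_i,S),\qquad f_i=\min\{d(z_i,S),\ d(z_i,w_i)-b_i\}-R_i .
\]
Both are $O(\xi)$ in absolute value. Let $G_{ij}$ be the length of a shortest path from $z_i$ to $z_j$ through $S$ and all $w_l$, minus $R_i+R_j$. We claim that
\begin{equation}\label{eq:G}
G_{ij}=c+2\textstyle\sum_lb_l+f_i+f_j+O(\eta).
\end{equation}

For the upper bound, go from $z_i$ to $S$, directly or through $w_i$, and likewise from $z_j$. Traverse $S$ between the two entry points at cost $c+O(\eta)$, and visit the remaining $w_l$ by round trips. For the lower bound, give weight $R_i+f_i$ to $z_i$, weight $b_l$ to $w_l$, and weight $0$ to the points of $S$. Every possible edge of the path is at least as long as the sum of the weights of its ends. This holds by definition, except for edges $z_iw_l$ and $w_iw_l$ with $l\neq i$, which have length $\Omega(\delta)$ and satisfy it by Lemma~\ref{lem:tripod}. Deleting the cities and the $w_l$ leaves at most four paths covering $S$. Now \eqref{eq:paths} gives \eqref{eq:G}.

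If $u$ has three neighbors, consider the continuous functions
\[
g_i=\tfrac12(G_{ij}+G_{il}-G_{jl}-c)-b_1-b_2-b_3=f_i+O(\eta),\qquad\{i,j,l\}=\{1,2,3\}.
\]
When $w_i$ is at the start of its path, $f_i\geq\tau-O(\eta)$. When it is at the end, $f_i\leq-\tau$. By the Poincar\'e--Miranda theorem, all $g_i$ vanish for some choice of the $w_i$. Then $G_{12}=G_{13}=G_{23}$. If $u$ has two neighbors, choose the $w_i$ arbitrarily.

Let $P_u$ consist of $S$ and the $w_i$. Then (i) holds with $c_u=G_{12}+2\pi_u=c+2\pi_u+O(\xi)$. For (ii), the paths have length at least $c-O(j\eta)$ by \eqref{eq:paths}, and every charge is at least $\pi_u-O(\xi)$. Since $\pi\leq\pi_u\leq2\pi$, either two more ends or one charge of $10\pi$ raises the cost above $c_u+\pi$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be compact, doubling and well connected, and let $0<\eps<s(X)$. There is $\kappa$ such that the following holds for infinitely many $n$. A circuit of polynomial size maps each 3-CNF formula with at most $n^{s(X)-\eps}$ clauses to an $(n,\kappa)$-set of $X$ and a threshold $\Lambda$. The set is given by its distance matrix, rescaled and rounded to $O(\log n)$ bits. If the formula is satisfiable, there is a tour of length at most $\Lambda$. Otherwise every tour is longer than $(1+n^{-\kappa})\Lambda$.

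Consequently, under weak ETH, for no $\eps>0$ can TSP on $(n,\kappa)$-sets of $X$ be solved in time $2^{O(n^{s(X)-\eps})}$ for all $\kappa$.
\end{theorem}

\begin{proof}
For some $\kappa_0$ and infinitely many $n_0$, we have $t(n_0,\kappa_0)\geq n_0^{s(X)-\eps/3}$. Take $W$ from Lemma~\ref{lem:mesh}, and $H$ from Lemma~\ref{lem:ham} with $\eps/3$ in place of $\eps$. Let $P$ consist of the cities and all sets $P_u$. It has at most $n=O(n_0\log n_0)$ points, and the construction accommodates $n^{s(X)-\eps}$ clauses. Put
\[
\Lambda_0=2\sum_zr_z+\sum_uc_u .
\]
If $H$ is Hamiltonian, Lemma~\ref{lem:district}(i) gives a tour of length $\Lambda_0$.

Conversely, take any tour, and distribute the length of its edges as follows. Edges inside $P_u$ go to $u$. An edge between a city $z$ and a point of $P_u$ gives $r_z$ to $z$ and the rest to $u$. An edge between two districts is split equally. An edge between two cities gives each its radius, and a surplus of $\Omega(\delta h)$ remains.

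Every city receives $2r_z$. By Lemma~\ref{lem:tripod}, an edge from $P_u$ to another district or to a non-adjacent city gives $u$ more than $10\pi h$. If the tour visits $P_u$ in a single run, the two ends of the run are not joined to the same city, since there are other points to visit. So Lemma~\ref{lem:district} shows that $u$ receives at least $c_u$. It receives at least $c_u+\pi h$ unless $P_u$ is visited in a single run between two neighbors of $u$. Hence the tour either traces a Hamiltonian cycle of $H$, or has length at least $\Lambda_0+\Gamma$, where $\Gamma=\Omega(\min_Wh)$.

By Lemma~\ref{lem:mesh}, $\diam(P)/\Gamma=n^{O(1)}$. Move every point to a nearest point of a fixed net of $X$ with spacing $\Gamma/(100n)$. The spread becomes polynomial, and the optimum changes by at most $\Gamma/50$. So we may take $\Lambda=\Lambda_0+\Gamma/2$, and $O(\log n)$ bits of precision suffice.

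Finally, each city, each set $P_u$ and the numbers $r_z,c_u$ depend only on a bounded neighborhood in the layout of $H$. There are $O(n)$ possibilities in total. The circuit stores all of them, together with the distances between their points.
\end{proof}

\section{Spanners and pathwidth}\label{sec:span}

A $c$-spanner of $P$ is a graph on $P$ whose shortest paths exceed the distances by a factor of at most $c$. Here $X$ need not be connected.

\begin{theorem}\label{thm:span}
For all $\kappa$ and $\eps>0$, every $(n,\kappa)$-set has a $(1+\eps)$-spanner of pathwidth at most $n^{s(X)+o(1)}$. Conversely, if $0<\eps<s(X)$, there is $\kappa$ such that for every $c\geq1$ and infinitely many $n$, every $c$-spanner of some $(n,\kappa)$-set has treewidth at least $n^{s(X)-\eps}$.
\end{theorem}

\begin{proof}
The greedy spanner is packed by Lemma~\ref{lem:packed}, and pathwidth exceeds treewidth by a factor $O(\log n)$ at most. For the converse, take a packed graph of treewidth at least $n^{s(X)-\eps/2}$, and route its edges along shortest paths of a $c$-spanner of its vertex set. Each vertex lies on $O(1)$ routes per dyadic length. Apply \eqref{eq:transfer}.
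\end{proof}

\section{Separator dimension and conformal dimension}\label{sec:conf}

\subsection{Combinatorially Loewner spaces}

Scale so that $\diam X=1$. Let $V_j$ be a maximal $2^{-j}$-separated set, and call the balls of radius $2^{-j}$ around its points \emph{cells}. For $\rho:V_j\to[0,\infty)$, the \emph{$\rho$-length} of a path is the sum of $\rho$ over the cells that it meets. The \emph{modulus} of a family of paths at level $j$ is the least value of $\sum\rho^p$ for which all its paths have $\rho$-length at least $1$. Modulus is subadditive.

An arcwise connected $X$ is \emph{combinatorially $p$-Loewner} \cite{BK}, where $p>1$, if there are positive increasing functions $\phi,\psi$, with $\psi(t)\to0$ as $t\to0$, such that the following holds. For all disjoint continua $A,B$ of diameter at least $2^{-j}$, the paths from $A$ to $B$ have modulus between $\phi(t)$ and $\psi(t)$, where $t=\min\{\diam A,\diam B\}/d(A,B)$. Such spaces satisfy (C1) \cite{BK}. We record two consequences.

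\begin{itemize}
\item[(L1)] For $r\geq2^{-j}$, the modulus of the paths from $\ball(x,r)$ to the outside of $\ball(x,Rr)$ tends to $0$ uniformly as $R\to\infty$.
\item[(L2)] For each $C$ there is $C'$ such that the following holds. Let $A,B\subset\ball(x,Cr)$ be continua of diameter at least $r\geq C'2^{-j}$. For every $\rho$, some path from $A$ to $B$ inside $\ball(x,C'r)$ has $\rho$-length at most $C'$ times the $\ell^p$-norm of $\rho$ on the cells meeting this ball.
\end{itemize}

For (L1), use (C1) to enclose the inner ball in a continuum of diameter $\Theta(r)$, and to cover the outer sphere by $O(1)$ continua whose diameter and distance from $x$ are $\Theta(Rr)$. For (L2), the paths that leave $\ball(x,C'r)$ have small modulus by (L1), so the others have modulus bounded below. In the same way we can discard the paths that come very close to a given point far from $A$. This proves (C2), so $X$ is well connected. Also $\dimC(X)=p$ \cite[Lemma 4.2]{EB}.

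Let $q=p/(p-1)$, and fix a large integer $k$. For $v\in V_j$, let $U_v$ be a set of $2^k$ points whose distances from $v$ are equally spaced in $(0,2^{-j}/10]$. Call distinct points $u,v\in V_j$ \emph{adjacent} if $d(u,v)\leq3\cdot2^{-j}$. The next proof uses the chaining technique of \cite{BK}.

\begin{lemma}\label{lem:flow}
For adjacent $u,v\in V_j$ there is a random path in $\ball(u,C2^{-j})$ whose ends are independent and uniform in $U_u$ and $U_v$, with the following property. Let $\theta(w)$ be the probability that it meets the cell of $w\in V_{j+k}$. Then $\|\theta\|_q\leq C$ and $\|\theta\|_\infty\leq\eta_k$. Here $C$ does not depend on $k$, and $\eta_k\to0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Fix $\rho$ on $V_{j+k}$ with $\|\rho\|_p\leq1$. By the minimax theorem, it suffices for the first bound to join random $x\in U_u$ and $y\in U_v$ by a path in $\ball(u,C2^{-j})$ with expected $\rho$-length $O(1)$.

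Let $a_i(x)$ be the $\ell^p$-norm of $\rho$ on the cells meeting $\ball(x,C2^{-j-i})$. For $0\leq i\leq k-O(1)$, (L2) gives a path in this ball with diameter $\Omega(2^{-j-i})$ and $\rho$-length $O(a_i(x))$. Use (L2) again to join consecutive paths. Join the last one to $x$ by (C1), through $O(1)$ cells. Do the same for $y$, and join the two paths with $i=0$. The union contains a path from $x$ to $y$ of $\rho$-length $O(\sum_i(a_i(x)+a_i(y)))$. A given cell contributes to $a_i(x)$ with probability $O(2^{-i})$. Hence $\mathbb{E}\,a_i(x)=O(2^{-i/p})$, and the sum is $O(1)$.

The paths have diameter at least $2^{-j}/2$. By (L1), those that meet a given cell $w$ therefore have modulus $o(1)$ as $k\to\infty$. For a weight $\rho$ witnessing this, $\theta(w)\leq\sum\rho\,\theta\leq\|\rho\|_p\|\theta\|_q=o(1)$.
\end{proof}

\begin{theorem}\label{thm:clp}
If $X$ is combinatorially $p$-Loewner, then $\dimS(X)=\dimC(X)=p$. Moreover, the reduction of Theorem~\ref{thm:main} exists for all large $n$.
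\end{theorem}

\begin{proof}
By Theorem~\ref{thm:qs}, it suffices to construct, for every $\eps>0$ and all large $m$, a mesh with $O(m^{q+\eps})$ vertices, spread $m^{O(1)}$ and treewidth $\Omega(m)$.

Let $\gamma_1$ be a path between two adjacent points of $V_k$. Given $\gamma_i$, replace it by a walk through centers of cells of level $ik$ that it meets, and erase loops. For each vertex $v$ of the walk, choose a point of $U_v$ independently. Join consecutive points by the paths of Lemma~\ref{lem:flow}, conditioned on their ends. The result is $\gamma_{i+1}$. The ends of the walks stay $\Omega(2^{-k})$ apart, so the two ends of $\gamma_i$ remain independent.

Let $\theta_i(w)$ be the probability that $\gamma_i$ meets the cell of $w\in V_{ik}$. Then $\theta_{i+1}(w)$ is at most a sum of $O(1)$ terms $\theta_i(u)\theta_{uv}(w)$, where $\theta_{uv}$ comes from Lemma~\ref{lem:flow}. So for some $C>1$ independent of $k$,
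\[
\|\theta_{i+1}\|_q^q\leq C\|\theta_i\|_q^q,\qquad\|\theta_{i+1}\|_\infty\leq C\eta_k\|\theta_i\|_\infty .
\]
Fix $k$ with $C\eta_k\leq C^{-1/\eps}$, and let $I$ be least with $C^{(I-1)/\eps}\geq m$. Then $\|\theta_I\|_\infty\leq1/m$, and $\sum_{i\leq I}\|\theta_i\|_q^q=O(m^\eps)$.

For $i\leq I$, the path $\gamma_I$ lies within $O(2^{-ik})$ of $\gamma_i$. Hence the probability that it meets $\ball(x,2^{-ik})$ is at most the sum of $\theta_i$ over $O(1)$ cells near $x$. For a large constant $C_1$, define
\[
h(x)=\sup\{r\leq1:\ \Pr[\gamma_I\text{ meets }\ball(x,r)]\leq C_1/m\}.
\]
This is a scale function, and $h\geq2^{-Ik}=m^{-O(1)}$.

Consider a mesh for $h$. All but $O(1)$ of its vertices $v$ satisfy $2^{-(i+1)k}<2h(v)\leq2^{-ik}$ for some $i$ with $1\leq i\leq I$. Some cell of level $ik$ near such a vertex has $\theta_i=\Omega(1/m)$. Each cell serves $O(1)$ vertices, and there are $O(m^q\|\theta_i\|_q^q)$ such cells at level $ik$. So the mesh has $O(m^{q+\eps})$ vertices.

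The shadow of $\gamma_I$ visits any given vertex with probability at most $C_1/m$. Every tree decomposition of the mesh has a bag $Z$ such that each component of the rest contains the first end of the shadow with probability at most $1/2$. Since the ends are independent, the shadow meets $Z$ with probability at least $1/2$. Thus $|Z|\geq m/(2C_1)$.
\end{proof}

\subsection{Planar spaces}

\begin{theorem}\label{thm:planar}
If $X$ satisfies (C1) and is homeomorphic to a subset of the plane, then $\dimS(X)\leq2$.
\end{theorem}

\begin{proof}
Let $W$ be a subgraph of a mesh with $N$ vertices. Draw its edges as paths using (C1). Each meets $O(1)$ others, so their intersection graph is a string graph of bounded degree. String graphs with $m$ edges have balanced separators of size $O(\sqrt m)$ \cite{Lee}. Hence this graph has treewidth $O(\sqrt N)$. It contains the line graph of $W$, so $\tw(W)=O(\sqrt N)$. Apply Lemma~\ref{lem:mesh}.
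\end{proof}

For $0<\alpha<1$, the square with the metric $|x-x'|+|y-y'|^\alpha$ is well connected and has conformal dimension $1+1/\alpha$ \cite[Section 4.1]{MT}. By Theorem~\ref{thm:planar}, its separator dimension is at most $2$.

\begin{thebibliography}{99}\small
\bibitem{Alon} N. Alon. Splitting necklaces. \emph{Adv. Math.} 63, 1987.
\bibitem{Bar} S. Bartlmae. Inapproximability of Euclidean Steiner Tree. arXiv:2611.24611, 2026.
\bibitem{BST} I. Benjamini, O. Schramm, \'A. Tim\'ar. On the separation profile of infinite graphs. \emph{Groups Geom. Dyn.} 6, 2012.
\bibitem{BBKK} M. de Berg, H. Bodlaender, S. Kisfaludi-Bak, S. Kolay. An ETH-tight exact algorithm for Euclidean TSP. FOCS 2018.
\bibitem{BK} M. Bourdon, B. Kleiner. Combinatorial modulus, the combinatorial Loewner property, and Coxeter groups. \emph{Groups Geom. Dyn.} 7, 2013.
\bibitem{EB} S. Eriksson-Bique. Equality of different definitions of conformal dimension for quasiself-similar and CLP spaces. \emph{Ann. Fenn. Math.} 49, 2024; arXiv:2309.11447.
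\bibitem{FHL} U. Feige, M. Hajiaghayi, J. R. Lee. Improved approximation algorithms for minimum weight vertex separators. \emph{SIAM J. Comput.} 38, 2008.
\bibitem{GJT} M. Garey, D. Johnson, R. Tarjan. The planar Hamiltonian circuit problem is NP-complete. \emph{SIAM J. Comput.} 5, 1976.
\bibitem{HP} S. Har-Peled. A simple proof of the existence of a planar separator. Manuscript, 2011.
\bibitem{Hei} J. Heinonen. \emph{Lectures on Analysis on Metric Spaces}. Springer, 2001.
\bibitem{HM} D. Hume, J. Mackay. Connecting conformal dimension and Poincar\'e profiles. arXiv:2511.10469, 2025.
\bibitem{HMT} D. Hume, J. Mackay, R. Tessera. Poincar\'e profiles of groups and spaces. \emph{Rev. Mat. Iberoam.} 36, 2020.
\bibitem{IPS} A. Itai, C. Papadimitriou, J. Szwarcfiter. Hamilton paths in grid graphs. \emph{SIAM J. Comput.} 11, 1982.
\bibitem{KL} S. Keith, T. Laakso. Conformal Assouad dimension and modulus. \emph{Geom. Funct. Anal.} 14, 2004.
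\bibitem{KB} S. Kisfaludi-Bak. A quasi-polynomial algorithm for well-spaced hyperbolic TSP. SoCG 2020.
\bibitem{Kwa} J. Kwapisz. Conformal dimension via $p$-resistance: Sierpi\'nski carpet. \emph{Ann. Acad. Sci. Fenn. Math.} 45, 2020.
\bibitem{LT} H. Le, C. Than. Greedy spanners in Euclidean spaces admit sublinear separators. SODA 2022.
\bibitem{Lee} J. R. Lee. Separators in region intersection graphs. ITCS 2017.
\bibitem{Mac08} J. Mackay. Existence of quasi-arcs. \emph{Proc. Amer. Math. Soc.} 136, 2008.
\bibitem{Mac10} J. Mackay. Spaces and groups with conformal dimension greater than one. \emph{Duke Math. J.} 153, 2010.
\bibitem{MT} J. Mackay, J. Tyson. \emph{Conformal Dimension: Theory and Application}. AMS, 2010.
\bibitem{Marx} D. Marx. Can you beat treewidth? \emph{Theory Comput.} 6, 2010.
\bibitem{MSW} D. Marx, P. Seymour, P. Wollan. Rooted grid minors. \emph{J. Combin. Theory Ser. B} 122, 2017.
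\bibitem{MS} D. Marx, A. Sidiropoulos. The limited blessing of low dimensionality. SoCG 2014.
\bibitem{Mat} J. Matou\v{s}ek. \emph{Using the Borsuk--Ulam Theorem}. Springer, 2003.
\bibitem{SSS} A. Sidiropoulos, K. Singhal, V. Sridhar. Fractal dimension and lower bounds for geometric problems. SoCG 2018.
\bibitem{SS} A. Sidiropoulos, V. Sridhar. Algorithmic interpretations of fractal dimension. SoCG 2017.
\bibitem{SW} W. Smith, N. Wormald. Geometric separator theorems and applications. FOCS 1998.
\bibitem{Vol} A. Volovikov. On a topological generalization of the Tverberg theorem. \emph{Math. Notes} 59, 1996.
\end{thebibliography}

\appendix
\section{Fractal dimension and spread}\label{sec:spread}

The Euclidean algorithm of \cite{SS} needs no bound on the spread. In general metric spaces, weak ETH implies that some bound is needed.

\begin{theorem}
Hamiltonicity of bipartite graphs with $n$ vertices on each side reduces to TSP on $2n$ points, in a family of metrics of fractal dimension zero.
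\end{theorem}

\begin{proof}
Let the two sides be $a_1,\ldots,a_n$ and $b_1,\ldots,b_n$. For distinct indices, put $d(a_i,a_l)=|4^{-i}-4^{-l}|$ and $d(b_j,b_l)=4^j+4^l$. Put $d(a_i,b_j)=4^j$ if $a_ib_j$ is an edge, and $d(a_i,b_j)=4^j+4^{-n}$ otherwise. This is a metric, since distinct points $a_i$ are at least $4^{-n}$ apart. An $r$-separated subset of a ball of radius $R\geq 2r$ has $O(\log(R/r))$ points.

Every tour has length at least $2\sum_j4^j$. Equality holds exactly when the tour uses no pair $a_ia_l$ and no non-edge $a_ib_j$. Such a tour alternates between the two sides, so it is a Hamiltonian cycle.
\end{proof}

\end{document}
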